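\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\mathbb{E}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\px}{\mathcal{P}}
\newcommand{\ux}{\mathcal{U}}
\newcommand{\sx}{\mathcal{S}}
\newcommand{\gx}{\mathcal{G}}
\newcommand{\lx}{\mathcal{L}}
\newcommand{\mx}{\mathcal{M}}
\newcommand{\fx}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{prediction}{Prediction}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}

\begin{document}
\title{Every mixed $p$-spin model is full replica symmetry breaking\\ at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every mixture and every external field, the support of the zero-temperature Parisi measure of the Ising mixed $p$-spin model contains an interval $[q_*,1)$. On this interval the measure has a smooth density of order $(1-t)^{-3/2}$. The support also contains an interval at every sufficiently low positive temperature, which confirms the prediction of full replica symmetry breaking in the form stated by Auffinger, Chen and Zeng. As a consequence, the entropy vanishes like the square of the temperature.
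\end{abstract}

\section{Introduction and main results}

\subsection{The Model and Parisi's Prediction}

A central question about mean field spin glasses is whether their overlaps fill a continuum at low temperature. We study it for the mixed $p$-spin model. Fix $h\in\rz$ and
\[
\xi(t)=\sum_{p\ge2}c_p^2t^p,\qquad 0<\sum_{p\geq 2}2^pc_p^2<\infty .
\]
The Hamiltonian $H_N$ is the Gaussian process on $\{-1,1\}^N$ with mean $h\sum_i\sigma_i$ and covariance $N\xi(R_{1,2})$, where $R_{1,2}=N^{-1}\sum_i\sigma_i^1\sigma_i^2$ is the overlap. The choice $\xi(t)=t^2/2$ gives the Sherrington--Kirkpatrick (SK) model. At inverse temperature $\beta$, the Gibbs measure $G_{N,\beta}$ has weights proportional to $e^{\beta H_N}$. The limiting free energy and the ground state energy are the almost sure limits
\[
F_\beta=\lim_{N\to\infty}\frac1{\beta N}\log\sum_\sigma e^{\beta H_N(\sigma)},\qquad
F_\infty=\lim_{N\to\infty}\max_\sigma\frac{H_N(\sigma)}N=\lim_{\beta\to\infty}F_\beta .
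\]

Both are given by Parisi's variational formula \cite{Parisi}, which we write in a form valid for all $\beta\in(0,\infty]$. Put $f_\beta(x)=\beta^{-1}\log(2\cosh\beta x)$ and $f_\infty(x)=|x|$. Let $\ux_\beta$ be the set of nondecreasing, right-continuous, integrable functions $\gamma:[0,1)\to[0,\infty)$ with $\gamma\le\beta$. For $\gamma\in\ux_\beta$, let $\Psi$ be the weak solution of
\[
\partial_t\Psi=-\frac{\xi''(t)}2\bigl(\partial_{xx}\Psi+\gamma(t)(\partial_x\Psi)^2\bigr),\qquad \Psi(1,\cdot)=f_\beta .
\]
Then
\begin{equation}\label{parisi}
F_\beta=\min_{\gamma\in\ux_\beta}\px_\beta(\gamma),\qquad \px_\beta(\gamma)=\Psi(0,h)-\frac12\int_0^1t\xi''(t)\gamma(t)\,dt .
\end{equation}
For finite $\beta$ this is due to Guerra \cite{Guerra}, Talagrand \cite{Tal} and Panchenko \cite{Pan}, and for $\beta=\infty$ to Auffinger and Chen \cite{AC17}. The minimizer $\gamma_\beta$ is unique \cite{ACuniq,CHL}. For finite $\beta$, the \emph{Parisi measure} $\mu_\beta$ is the probability measure on $[0,1]$ with $\mu_\beta([0,t])=\gamma_\beta(t)/\beta$ for $t<1$. At zero temperature it is the measure $\mu_\infty$ on $[0,1)$ with $\mu_\infty([0,t])=\gamma_\infty(t)$. The model is \emph{full replica symmetry breaking} (FRSB) if the support of its Parisi measure contains a nondegenerate interval. Auffinger, Chen and Zeng \cite{ACZ} formulated the following statement.

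\begin{prediction}[Parisi]
Whatever the mixture $\xi$ and the field $h$, the model is FRSB once $\beta$ is large enough.
\end{prediction}

The main theorem of \cite{ACZ} says that $\mu_\infty$ has infinite support for all $\xi$ and $h$. Whether this support contains an interval was left open there.

Intervals have since been found in the pure models. For the SK model with $h=0$, Zhou \cite{Zhou1} proved FRSB for $\beta$ slightly above $1$, and Lopatto \cite{L1} showed that the support is an interval $[0,q_\beta]$ for every finite $\beta>1$. For the same model, H.-B.~Chen \cite{HBC} proved that $1<\beta^2(1-q_\beta)<2$ and that $\mu_\infty$ has a smooth density and support $[0,1)$; see also \cite{OAI} for the support. Lopatto \cite{L2} then proved that, in the SK model with a field, the support is connected at every positive temperature. For the pure $p$-spin models with $p\ge3$ and $h=0$, Zhou \cite{Zhou2} established the Gardner transition to an FRSB phase. To our knowledge, the theorem of \cite{ACZ} has remained the best result for general $\xi$ and $h$, and FRSB at zero temperature was known only for the SK model without field.

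\subsection{Main Results}

We prove the prediction for all $\xi$ and $h$, and we determine the order of the Parisi measure near $1$. The notation $A\asymp B$ means that $A/B$ lies between two positive \emph{absolute} constants. In particular, these constants do not depend on $\xi$, $h$ or $\beta$. Our first result concerns zero temperature.

\begin{theorem}\label{th:zero}
For any $\xi$ and $h$, there exists $q_*\in(0,1)$ such that the support of $\mu_\infty$ contains $[q_*,1)$. On $(q_*,1)$ the function $\gamma=\gamma_\infty$ is infinitely differentiable and satisfies
\begin{equation}\label{rates}
\gamma(t)\asymp\frac{(1-t)^{-1/2}}{\sqrt{\xi''(1)}},\qquad \gamma'(t)\asymp\frac{(1-t)^{-3/2}}{\sqrt{\xi''(1)}} .
\end{equation}
\end{theorem}

\begin{remark}
The whole support need not be an interval: it has a gap in the pure $p$-spin models with even $p\geq4$ and $h=0$ \cite{CGPR}. Theorem \ref{th:zero} shows that gaps cannot occur near $1$. Together with \cite[Proposition 1]{ACZ}, it implies the following for every $t\in[q_*,1)$ and $\varepsilon>0$. Outside an event of exponentially small probability, there are two configurations with energy at least $N(F_\infty-\varepsilon)$ whose overlap is within $\varepsilon$ of $t$.
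\end{remark}

We next turn to positive temperature. Let $q_\beta$ be the largest point of the support of $\mu_\beta$.

\begin{theorem}\label{th:pos}
For any $\xi$ and $h$, there exist $q_*\in(0,1)$ and $\beta_*<\infty$ such that, for all $\beta\in[\beta_*,\infty)$, we have $q_\beta>q_*$ and the support of $\mu_\beta$ contains $[q_*,q_\beta]$. On $(q_*,q_\beta)$ the function $\gamma=\gamma_\beta$ is infinitely differentiable and satisfies \eqref{rates}. Moreover, with an absolute constant $\delta>0$,
\begin{equation}\label{edge}
1\le\xi''(1)\beta^2(1-q_\beta)\le\frac52,\qquad \delta\le\mu_\beta(\{q_\beta\})\le1-\delta .
\end{equation}
\end{theorem}

These estimates give the rate at which the system approaches its ground state.

\begin{theorem}\label{th:entropy}
For any $\xi$ and $h$ and all $\beta\in[\beta_*,\infty)$, the entropy per spin $-N^{-1}\sum_\sigma G_{N,\beta}(\sigma)\log G_{N,\beta}(\sigma)$ converges almost surely to a constant $S_\beta$, and
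\[
S_\beta\asymp\frac1{\xi''(1)\beta^2},\qquad F_\beta-F_\infty\asymp\frac1{\xi''(1)\beta^3}.
\]
\end{theorem}

\begin{remark}
For the SK model these exponents were predicted in the physics literature; see Thouless, Anderson and Palmer \cite{TAP} for the entropy and Pankov \cite{Pankov} for \eqref{rates}. We know of no earlier proof of \eqref{rates} or of Theorem \ref{th:entropy}, even for the SK model without field. For that model, bounds sharper than \eqref{edge} on $1-q_\beta$, and explicit lower bounds on the atom, are in \cite{HBC,L1}. Pankov's ansatz also predicts that $\gamma_\infty(t)\sqrt{1-t}$ converges as $t\uparrow1$. We do not prove this.
\end{remark}

In a strong field, our argument applies to the entire support.

\begin{theorem}\label{th:field}
For any $\xi$, there exists $h_0$ such that the support of $\mu_\beta$ is connected for all $|h|\ge h_0$ and all $\beta\in(0,\infty]$.
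\end{theorem}

\subsection{Our Approach}

Let $\theta$ be the inverse function of $\xi'$. After a time change, the support lies in the set where a self-consistency function $\Gamma$ equals $\theta$. Any gap in the support contains a point at which
\[
\Gamma'\ge\theta',\qquad\Gamma''=\theta'',\qquad\Gamma'''\le\theta'''.
\]
In the SK model $\theta$ is linear, and Lopatto \cite{L1} excludes gaps for $h=0$ by proving that $\Gamma''=0$ implies $\Gamma'''>0$. His proof writes $\Gamma'''$ as a sum of two covariances, whose signs come from shape inequalities for the Parisi PDE and its diffusion. We use both ingredients, and reprove them in the form we need. For a general mixture the sign of $\Gamma'''$ is not enough, because $\theta''$ and $\theta'''$ do not vanish. In addition, a field destroys the symmetry behind the shape inequalities for the diffusion.

Our new ingredient is a quantitative, scale-invariant version of Lopatto's implication. We show that a single number, the curvature $\lambda$ of the PDE solution at the origin, controls all the relevant quantities up to absolute constants. This gives $\Gamma'''/\Gamma'\asymp\lambda^4$ whenever $|\Gamma''|/\Gamma'$ is small compared with $\lambda^2$. Near overlap $1$ and at low temperature, $\lambda$ is large for every $\gamma$, so the derivatives of $\theta$ are negligible. The field is negligible too, since it changes the logarithmic derivative of the density of the diffusion by a bounded amount, while the relevant length is $1/\lambda$. On the support, the same estimate becomes $\gamma'\asymp\xi''(1)\gamma^3$, which yields \eqref{rates}. The proofs do not use the results of \cite{ACZ}.

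\section{A scale-invariant estimate for the Parisi PDE}

In this section $\beta\in(0,\infty]$ and $\gamma\in\ux_\beta$ are arbitrary. Put $b=\xi'(1)$. The inverse $\theta:[0,b]\to[0,1]$ of $\xi'$ is smooth on $(0,b]$, and $\theta'\ge1/\xi''(1)$ there. Set $m=\gamma\circ\theta$ and $\Phi(s,x)=\Psi(\theta(s),x)$, so that
\begin{equation}\label{pde}
\Phi_s=-\tfrac12\bigl(\Phi_{xx}+m\Phi_x^2\bigr),\qquad\Phi(b,\cdot)=f_\beta,\qquad
\px_\beta(\gamma)=\Phi(0,h)-\frac12\int_0^b\theta m\,ds .
\end{equation}
We write
\[
u=\Phi_x,\qquad C=\Phi_{xx},\qquad\lambda(s)=C(s,0).
\]
For a standard Brownian motion $W$, let $X$ solve $dX_s=m(s)u(s,X_s)\,ds+dW_s$ with $X_0=h$. Inside an expectation, derivatives of $\Phi$ are evaluated at $(s,X_s)$ unless another argument is shown. Define
\[
\Gamma(s)=\e u^2,\qquad I(s)=\e\bigl[C_x^2-2mC^3\bigr],\qquad J(s)=\e\bigl[C_{xx}^2-12mCC_x^2+6m^2C^4\bigr].
\]
The goal of this section is the following estimate.

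\begin{theorem}\label{th:key}
There is an absolute constant $\delta\in(0,1/10]$ with the following property. Suppose that $s\in(0,b)$ and $\lambda=\lambda(s)$ satisfy
\begin{equation}\label{large}
s^{-1/2}+|h|/s\le\delta\lambda .
\end{equation}
Then
\begin{equation}\label{key1}
1\le\frac{\lambda\,\e C}{\e C^2}\le\frac94,\qquad
\frac{\lambda\,\e[(1+\lambda|X_s|)C]}{\e C^2}\le\frac1\delta,\qquad
\frac49\le\frac{\e C^3}{\lambda\,\e C^2}\le1 .
\end{equation}
If in addition $|I(s)|\le\delta\lambda^2\,\e C^2$, then
\begin{equation}\label{key2}
\delta\lambda\le m(s)\le(1-\delta)\lambda,\qquad \delta\lambda^4\le\frac{J(s)}{\e C^2}\le\frac{\lambda^4}\delta .
\end{equation}
\end{theorem}

The proof occupies the next three subsections.

\subsection{Probabilistic representations}

We use the standard regularity theory of \eqref{pde}; see \cite{ACprop,JT16,CHL} and \cite[Section 3.1]{HBC}. The function $\Phi(s,\cdot)$ is even, convex and $1$-Lipschitz. For $j\ge1$ and $r<b$, the derivative $\partial_x^j\Phi$ is continuous and bounded on $[0,r]\times\rz$. The equation and its $x$-derivatives hold in time-integrated form, and It\^o's formula applies to them. Finally, if $\beta_n\to\beta$ and the coefficients $m_n\le\beta_n$ converge to $m$ in $L^1$, then $\Phi_n\to\Phi$ uniformly and $\partial_x^j\Phi_n\to\partial_x^j\Phi$ locally uniformly on $[0,b)\times\rz$. By Gronwall's inequality the diffusions then converge pathwise at each time $s<b$.

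Let $\lx=\partial_s+\frac12\partial_{xx}+mu\partial_x$. Differentiating \eqref{pde} gives
\begin{equation}\label{L}
\lx u=0,\qquad\lx C=-mC^2,\qquad\lx C_x=-3mCC_x .
\end{equation}
If $\Pi$ is a polynomial in $u,C,C_x,\dots$, It\^o's formula shows that $\e\Pi$ is locally Lipschitz on $[0,b)$ and that
\begin{equation}\label{poly}
(\e\Pi)'=\e\Pi_0+m\,\e\Pi_1\quad\text{a.e.}
\end{equation}
for two polynomials $\Pi_0,\Pi_1$ of the same kind. In particular $\Gamma'=\e C^2$ everywhere, and almost everywhere
\begin{equation}\label{ito}
\Gamma''=I,\qquad(\e C_x^2)'-2m(\e C^3)'=\e[C_{xx}^2-6mCC_x^2]-6m\,\e[CC_x^2-mC^4]=J .
\end{equation}
On an open interval where $m$ is constant, $\Gamma$ is therefore smooth and $\Gamma'''=J$.

Put $\ell(s)=\sqrt{b-s}+1/\beta$. We claim that
\begin{equation}\label{sandwich}
0\le\Phi(s,x)-|x|-\frac12\int_s^bm\le\ell(s).
\end{equation}
We may assume $x\ge0$. Note that $|x|\le f_\beta(x)\le|x|+1/\beta$. Along Brownian motion the drift of $\Phi$ is $-mu^2/2\ge-m/2$, which gives the upper bound. Along Brownian motion with drift $m$ it is $m(u-u^2/2)\le m/2$, which gives the lower bound. The first computation also shows that $\Phi(s,\cdot)\to f_\beta$ uniformly as $s\uparrow b$. From \eqref{sandwich},
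\begin{equation}\label{area}
\int_0^\infty(1-u(s,x))\,dx\le\ell(s).
\end{equation}
Thus $u(s,x)\to1$ as $x\to\infty$, and $C(s,\cdot)$ is not identically zero. By Girsanov's theorem the transition laws of $X$ are equivalent to Lebesgue measure. Since $C\ge0$ and $\lx C\le0$, it follows that $C>0$ on $[0,b)\times\rz$.

We also need the density of $X_s$ for $s\in(0,b)$. Let $dm$ be the Stieltjes measure of $m$, including an atom of mass $m(0)$ at $0$. By \eqref{pde}, the Girsanov exponent of $X$ relative to $h+W$ is
\[
\int_0^sm(v)\,d\Phi(v,h+W_v)=m(s)\Phi(s,h+W_s)-\int_{[0,s]}\Phi(v,h+W_v)\,dm(v).
\]
Hence $X_s$ has density $\exp(m(s)\Phi(s,x)-V(s,x))$, where
\begin{equation}\label{bridge}
e^{-V(s,x)}=\frac{e^{-(x-h)^2/2s}}{\sqrt{2\pi s}}\;\e\exp\Bigl(-\int_{[0,s]}\Phi(v,Y_v)\,dm(v)\Bigr)
\end{equation}
and $Y_v=h+\frac vs(x-h)+W_v-\frac vsW_s$. Differentiating under the expectation shows that the $x$-derivatives of $V-(x-h)^2/2s$ of each positive order are bounded, locally uniformly in $s$. We write $V^0$ for the function defined by \eqref{bridge} with the \emph{same} $m$ and $\Phi$ but with $h=0$. It is even in $x$.

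\subsection{Three auxiliary lemmas}

Introduce the functions
\[
z=-\frac{C_x}{2C},\qquad a=mC,\qquad k=z_x-a .
\]
Then $z$ is odd in $x$, while $a$ and $k$ are even, and
\begin{equation}\label{rules}
C_x=-2zC,\qquad z_x=k+a,\qquad a_x=-2az .
\end{equation}

\begin{lemma}\label{lem:back}
For $s\in[0,b)$ and $x\ge0$ we have $k\ge0$, $z\ge0$ and $-2zk\le k_x\le zk$. Thus $C$ and $kC^{1/2}$ are nonincreasing in $x\ge0$, and $k/C$ is nondecreasing. Moreover, $\lambda$ is nondecreasing in $s$.
\end{lemma}

\begin{lemma}\label{lem:forw}
For $s\in(0,b)$ we have
\[
\frac1s\le V^0_{xx}\le\frac1s+m(s)\lambda(s)\quad\text{and}\quad|V_x-V^0_x|\le\frac{|h|}s\quad\text{on }\rz,
\]
and $V^0_{xxx}\le0$ on $[0,\infty)$.
\end{lemma}

\begin{remark}
At positive temperature, the inequalities $k\ge0$, $k_x\le zk$, $V^0_{xx}\ge1/s$ and $V^0_{xxx}\le0$ are (S1) and (S3)--(S5) of \cite{L1}. The monotonicity of $k/C$ also belongs to the Cole--Hopf inequalities developed in earlier versions of \cite{L1} and in \cite{HBC}. We claim no novelty for Lemma \ref{lem:back}. The additional estimates needed here are the upper bound on $V_{xx}^0$, the comparison of $V$ with $V^0$, and Lemma \ref{lem:profile} below.
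\end{remark}

It suffices to prove both lemmas when $\beta<\infty$ and $m$ is a step function. Indeed, fix $s$ and take finite partitions of $[0,b]$ that contain $s$ and have mesh tending to zero. On each cell, let $m_n$ be the value of $m$ at the left endpoint. Take $\beta_n=\beta$ if $\beta<\infty$, and otherwise take $\beta_n\to\infty$ with $\beta_n\ge\sup m_n$. Then $m_n\to m$ in $L^1$, $m_n(s)=m(s)$, and $dm_n\to dm$ weakly on $[0,s]$. Lemma \ref{lem:back} passes to the limit because the derivatives of $\Phi_n$ converge and $C>0$. By \eqref{bridge}, $V_n(s,\cdot)$ and $V_n^0(s,\cdot)$ converge pointwise. Lemma \ref{lem:forw} therefore passes to the limit too, since its assertions can be expressed through finite differences.

\begin{proof}[\bf Proof of Lemma \ref{lem:back}]
Let $\beta<\infty$ and let $m$ be a step function. By Lemma \ref{lem:tail} in the appendix, $z$, $a$, $k$ and all their $x$-derivatives are bounded. Put $g_1=k_x+2zk$ and $g_2=zk-k_x$. We propagate the inequalities $k,g_1,g_2\ge0$ on $x\ge0$ backward in time.

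For the profile $f_\beta$ and the value $m=\beta$, all three functions vanish. Lowering $m$ by $\epsilon\ge0$ with the profile fixed adds $\epsilon C$ to $k$, leaves $g_1$ unchanged, and adds $3\epsilon zC$ to $g_2$. Also, $k\ge0$ implies $z\ge0$ on $x\ge0$, by \eqref{rules}. So the inequalities hold at the terminal time and survive each jump of $m$.

On an interval where $m$ is constant, let $\mx=\lx-2z\partial_x$. From \eqref{L} we get $\lx\log C=-a-2z^2$, and differentiating in $x$ gives $\lx z=2zk$. Hence
\[
\mx z=-2az,\qquad\mx a=4az^2-a^2 .
\]
The rules $\mx(g_x)=(\mx g)_x+(2k+a)g_x$ and $\mx(fg)=f\mx g+g\mx f+f_xg_x$ now give
\[
\mx k=(2k+a)k,\qquad\mx k_x=(6k+2a)k_x-2azk,\qquad\mx(zk)=(2k-a)zk+(k+a)k_x .
\]
Consequently,
\[
\mx g_1-(8k+4a)g_1=-12(k+a)zk,\qquad\mx g_2-(5k+a)g_2=-3zk^2 .
\]
All coefficients and solutions here are bounded. The maximum principle on $\rz$ gives $k\ge0$, and so $z\ge0$ for $x\ge0$. The two right-hand sides in the last display are then nonpositive for $x\ge0$. Since $g_1$ and $g_2$ vanish at $x=0$, the maximum principle on the half-line gives $g_1,g_2\ge0$.

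Finally, $(k/C)_x=g_1/C$ and $(kC^{1/2})_x=-g_2C^{1/2}$, and the equation $\lx C=-aC$ at $x=0$ reads $\lambda'=\lambda k(s,0)\ge0$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:forw}]
Again let $m$ be a step function. Put $d=V_{xx}-1/s$ and $y=s(V_x-V_x^0)$. Before the first positive jump of $m$, formula \eqref{bridge} gives $d=0$, $y=-h$ and $V^0_{xxx}=0$. At a jump of size $\epsilon$ at time $r$, both $V$ and $V^0$ increase by $\epsilon\Phi(r,\cdot)$. So $y$ does not change, $d$ increases by $\epsilon C\in[0,\epsilon\lambda(r)]$, and $V^0_{xxx}$ changes by $\epsilon C_x$, which is nonpositive for $x\ge0$.

Between jumps, $e^{-V}$ and $e^{-V^0}$ solve the forward heat equation, that is, $V_s=\frac12(V_{xx}-V_x^2)$ and likewise for $V^0$. Let $\fx=\partial_s-\frac12\partial_{xx}+V_x\partial_x$, and define $\fx^0$ in the same way from $V^0$. Then
\[
\fx d=-(V_{xx}+1/s)\,d,\qquad\fx^0y=-d\cdot y,\qquad\fx^0V^0_{xxx}=-3V^0_{xx}V^0_{xxx}.
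\]
Away from $s=0$, the drifts are Lipschitz in $x$, and the solutions and zeroth-order coefficients are bounded. So the maximum principle applies. The first equation preserves $d\ge0$. It follows that $\sup_xd$ and $\sup_x|y|$ do not increase between jumps. The third equation preserves $V^0_{xxx}\le0$ on the half-line, because $V^0_{xxx}(s,0)=0$. Thus $|y|\le|h|$ and
\[
0\le d\le\int_{[0,s]}\lambda\,dm\le m(s)\lambda(s).
\]
The last bound holds for every $h$, in particular for $h=0$.
\end{proof}

At a fixed time $s$ we may \emph{normalize} $\lambda$ to be $1$, by replacing $\Phi(x)$, $V(x)$, $V^0(x)$ and $m$ with $\lambda\Phi(x/\lambda)$, $V(x/\lambda)$, $V^0(x/\lambda)$ and $m/\lambda$. At corresponding points this leaves $u$ unchanged, divides $C$ and $z$ by $\lambda$, and divides $a$ and $k$ by $\lambda^2$. It preserves \eqref{rules} and the spatial inequalities of Lemma \ref{lem:back}. The next lemma shows that the normalized profile is controlled by absolute constants.

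\begin{lemma}\label{lem:profile}
Fix $s\in[0,b)$ and put $\kappa=z_x(s,0)/\lambda^2$. Then
\[
\tfrac15\le\kappa\le1,\qquad m\le\lambda,\qquad\lambda\ge\frac1{2\ell(s)} .
\]
Moreover, for $x\ge0$,
\begin{gather*}
\lambda(1-u^2)\le C\le\lambda\sqrt{5(1-u^2)},\qquad u\ge\tanh\lambda x,\\
\tfrac15\lambda u\le z\le\sqrt2\,\lambda(\lambda/C)^{1/4},\qquad C\le\lambda(\cosh\lambda x)^{-2/5}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $u\le\lambda x$, \eqref{area} gives $\ell(s)\ge1/(2\lambda)$. For the remaining claims, normalize $\lambda=1$ and use $u\in[0,1)$ as a coordinate on $x\ge0$. Then
\[
\frac{dC}{du}=-2z,\qquad\frac{dz}{du}=m+\frac kC .
\]
By Lemma \ref{lem:back}, $z$ is a convex function of $u$. It vanishes at $0$ and has slope $\kappa\ge m$ there, so $z\ge\kappa u$. The function $C$ is monotone and integrable in $x$, so it tends to zero. Hence $2\int_0^1z\,du=1$, which gives $\kappa\le1$. By convexity,
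\[
1-C=2u\int_0^1z(uv)\,dv\le2u^2\int_0^1z(v)\,dv=u^2 .
\]
Thus $u_x\ge1-u^2$, and $u\ge\tanh x$.

Next, $k\le k(0)C^{-1/2}$ and $a\le mC^{-1/2}$, so $z_x\le\kappa C^{-1/2}$. Since $(C^{-1/2})_x=zC^{-1/2}$, multiplying by $2z$ and integrating gives
\[
z^2\le2\kappa(C^{-1/2}-1)\le2\kappa\bigl((1-u^2)^{-1/2}-1\bigr).
\]
This proves the upper bound on $z$, and also $\int_0^1z^2\,du\le(\pi-2)\kappa$. By the Cauchy--Schwarz inequality,
\[
C^2=\Bigl(2\int_u^1z\Bigr)^2\le4(\pi-2)\kappa(1-u)\le5\kappa(1-u^2).
\]
Taking $u=0$ gives $\kappa\ge1/5$. Finally, integrate $(\log C)_x=-2z\le-\frac25\tanh x$.
\end{proof}

\subsection{Proof of Theorem \ref{th:key}}

Fix $s$ and normalize $\lambda=1$. Below, $c$ and $K$ denote positive absolute constants that do not depend on $\delta$ and may change from line to line. By \eqref{large} and Lemmas \ref{lem:forw} and \ref{lem:profile},
\begin{equation}\label{Vnorm}
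0\le m\le1,\qquad0\le V^0_{xx}\le2,\qquad|V_x-V_x^0|\le\delta .
\end{equation}
In Steps 1--3 we work on $x\geq0$ with the zero-field density.

\medskip\noindent\emph{Step 1: the weight.} Define
\[
w=C^2\exp\bigl(m(\Phi-\Phi(0))-(V^0-V^0(0))\bigr),\qquad M=z-mu+V^0_x .
\]
Then $w_x=-(3z+M)w$, $M(0)=0$, and $M_x=k+V^0_{xx}\ge0$. So $M\ge0$, and $w/C^{3/2}$ is nonincreasing. Using also \eqref{Vnorm} and Lemma \ref{lem:profile}, we obtain
\begin{equation}\label{weight}
C^2e^{-x^2}\le w\le C^{3/2},\qquad1-x^2\le C\le Ke^{-2x/5}.
\end{equation}
Let $\av\cdot$, $\Var$ and $\Cov$ refer to the probability measure on $[0,\infty)$ with density proportional to $w$. By \eqref{weight}, this density is at most $KC^{3/2}$ everywhere and at least $c$ on $[0,1/2]$. On that interval, $z\ge cx$ and $-C_x=2zC\ge cx$. Therefore
\begin{equation}\label{nondeg}
\av{z^2}\ge c,\qquad\Var(C)\ge c,\qquad\av{(1+x)/C}\le K .
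\end{equation}
Since $w/C^{3/2}$ is nonincreasing and $1/C$ is nondecreasing, Chebyshev's correlation inequality gives, as in \cite[Section 2]{HBC},
\begin{equation}\label{two}
\av{1/C}\le\frac{\int_0^\infty C^{1/2}dx}{\int_0^\infty C^{3/2}dx}=\frac{\int_0^1C^{-1/2}du}{\int_0^1C^{1/2}du}\le\frac{\pi/2}{\pi/4}=2 .
\end{equation}
The last inequality uses $C\ge1-u^2$.

\medskip\noindent\emph{Step 2: Lopatto's decomposition.} By \eqref{rules}, the integrands of $I$ and $J$ are $C^2\psi$ and $C^2\chi$, where
\[
\psi=4z^2-2a,\qquad\chi=4(2z^2-k-a)^2-48az^2+6a^2 .
\]
As in \cite{L1}, up to constant factors, define
\[
P=\tfrac12(M^2-V^0_{xx}+z^2+a),\qquad Q=z^2+a-2k,\qquad R=2(z^2+Mz-k).
\]
Put also $\Theta=(2z^2-a)M+11az-4z^3$ and $A=\frac12\psi(M^2-V^0_{xx})+2MzQ$. Expanding with \eqref{rules} and $M_x=k+V^0_{xx}$, we find
\begin{align*}
\psi P+RQ&=A+4z^4+3az^2-6kz^2-a^2-2ak+4k^2,\\
\Theta_x-(3z+M)\Theta&=-A+12z^4-67az^2-10kz^2+11a^2+10ak .
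\end{align*}
The right-hand sides add up to $\chi$. This proves the first of the identities
\begin{equation}\label{pointwise}
\chi=\psi P+RQ+\frac{(w\Theta)_x}w,\qquad\psi+R=-\frac{2(wz)_x}w ,
\end{equation}
and the second follows directly from \eqref{rules}.

We have $0\le a\le1$, $0\le k\le C^{-1/2}$, $z^2\le2C^{-1/2}$ and $0\le M\le z+2x\le KC^{-1/4}$. Hence
\begin{equation}\label{growth}
|\psi|+|P|+|Q|+|R|\le KC^{-1/2},\qquad|\chi|\le KC^{-1},\qquad|\Theta|\le KC^{-3/4}.
\end{equation}
By \eqref{weight}, every term in \eqref{pointwise} is integrable against $w$, and $w\Theta$ and $wz$ vanish at infinity. They also vanish at $0$. So $\av R=-\av\psi$ and
\begin{equation}\label{cov}
\av\chi=\Cov(\psi,P)+\Cov(R,Q)+\av\psi\av{P-Q}.
\end{equation}

\medskip\noindent\emph{Step 3: a uniform lower bound.} Put $k_0=k(0)=\kappa-m$. By Lemma \ref{lem:back},
\[
k_0C\le k\le k_0C^{-1/2},\qquad z_x\ge\kappa C .
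\]
The functions $Q$ and $R$ are nondecreasing, because
\[
Q_x=2(zk-k_x)\ge0,\qquad\tfrac12R_x=2z(k+a)+(Mz)_x-k_x\ge0 .
\]
So $\Cov(R,Q)\ge0$. Next, using $V^0_{xxx}\le0$,
\[
\psi_x=8zz_x+4az\ge4\kappa(-C_x),\qquad P_x=MM_x-\tfrac12V^0_{xxx}+zk\ge\tfrac12k_0(-C_x).
\]
It follows that $(\psi(x)-\psi(x'))(P(x)-P(x'))\ge2\kappa k_0(C(x)-C(x'))^2$ for all $x,x'\ge0$. Integrating in both variables gives
\begin{equation}\label{covlow}
\Cov(\psi,P)\ge2\kappa k_0\Var(C)\ge ck_0 .
\end{equation}
To bound $k_0$ from below, we use $\av R=-\av\psi$ and \eqref{two}:
\[
2k_0\ge k_0\av{C^{-1/2}}\ge\av k=\av{z^2+Mz}+\tfrac12\av\psi\ge\av{z^2}-\tfrac12|\av\psi| .
\]
We also have $m\le1-k_0$ and $m\ge\av a=2\av{z^2}-\frac12\av\psi$. Combining these bounds with \eqref{nondeg} and \eqref{growth}--\eqref{covlow}, we conclude that
\begin{equation}\label{zerofield}
\min\{m,\;1-m,\;\av\chi\}\ge c-K|\av\psi|,\qquad\av\chi\le K .
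\end{equation}

\medskip\noindent\emph{Step 4: restoring the field.} The density of $X_s$ is $e^{V^0-V}$ times the zero-field density. Let $\zeta=(V^0-V)-(V^0-V)(0)$ and $\omega(x)=\frac12(e^{\zeta(x)}+e^{\zeta(-x)})$. For an even function $g$,
\[
\frac{\e[gC^2]}{\e C^2}=\frac{\av{g\omega}}{\av\omega}.
\]
By \eqref{Vnorm} and $\delta\le1/10$, we have $\omega\ge e^{-x/10}$ and $|\omega-1|\le\delta xe^{x/10}$. By \eqref{weight}, $w/C\le Ke^{-x/5}$. Hence
\begin{equation}\label{transfer}
\Bigl|\frac{\e[gC^2]}{\e C^2}-\av g\Bigr|\le K\delta\qquad\text{whenever }|g|\le\frac{1+|x|}C .
\end{equation}
For small $\delta$, the first two upper bounds in \eqref{key1} follow from \eqref{transfer}, \eqref{two} and \eqref{nondeg}. The other bounds in \eqref{key1} follow from $C\le1$ and $(\e C^2)^2\le\e C\,\e C^3$.

Now assume $|I|\le\delta\,\e C^2$. By \eqref{growth} and \eqref{transfer}, we have $|\av\psi|\le K\delta$ and $|J/\e C^2-\av\chi|\le K\delta$. So \eqref{zerofield} implies \eqref{key2} when $\delta$ is a small enough absolute constant. Undoing the normalization gives the stated powers of $\lambda$.\qed

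\section{Proofs of main results}

From now on $\gamma=\gamma_\beta$ is the minimizer in \eqref{parisi}. Let $\sx$ be the support of $dm$ in $[0,b)$, and put
\[
\gx(s)=\int_s^b(\Gamma-\theta).
\]
We begin with a comparison inequality. Let $\tilde\Phi$, $\tilde X$ and $\tilde\lx$ correspond to another inverse temperature and another admissible coefficient $\tilde m$, and let $\Delta=\tilde\Phi-\Phi$. Subtracting the two equations gives $\tilde\lx\Delta=\frac12\tilde m\Delta_x^2-\frac12(\tilde m-m)u^2$. Hence, for $s<b$,
\begin{equation}\label{compare}
\Delta(0,h)\le\e\Delta(s,\tilde X_s)+\frac12\int_0^s(\tilde m-m)(v)\,\e u(v,\tilde X_v)^2\,dv .
\end{equation}
Parts (a)--(c) of the next lemma are the usual optimality conditions \cite{WKC,CHL,JT17}. We include a proof that covers all $\xi$ and $\beta$ at once.

\begin{lemma}\label{lem:opt}
The following hold for every $\beta\in(0,\infty]$.
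\begin{enumerate}
\item[\rm(a)] Every $s\in\sx$ minimizes $\gx$ on $[0,b)$ and satisfies $\Gamma(s)=\theta(s)$. If also $s>0$, then $\Gamma'(s)\le\theta'(s)$.
\item[\rm(b)] If $m(b-)<\beta$, then $\gx\ge0$.
\item[\rm(c)] If $\beta<\infty$, then $q_\beta<1$. With $s_\beta=\xi'(q_\beta)$, we have $m(s)=\beta$ and $\Phi(s,\cdot)=f_\beta+\beta(b-s)/2$ for $s\in[s_\beta,b)$.
\item[\rm(d)] For all $s<b$, we have $m(s)\le\sqrt b\big/\int_s^b(1-\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat m$ be admissible for the same $\beta$. Apply \eqref{compare} to $\tilde m=m+\epsilon(\hat m-m)$ and let $s\uparrow b$. Then use minimality, divide by $\epsilon$, and let $\epsilon\downarrow0$. By dominated convergence,
\[
\int_0^b(\hat m-m)(\Gamma-\theta)\ge0 .
\]
Adding a small atom at $s$ to $dm$ proves (b). Next let $s\in\sx$, and move the mass of a small neighborhood $U$ of $s$ to any $r\in[0,b)$. This gives $\int_U(\gx(r)-\gx)\,dm\ge0$, and shrinking $U$ gives $\gx(r)\ge\gx(s)$. The rest of (a) consists of the first- and second-order conditions at a minimum. At $s=0$ the first-order condition is $\Gamma(0)\le\theta(0)=0$, which forces equality.

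If $\beta<\infty$, then $\Gamma(b-)=\e\tanh^2(\beta X_b)<1=\theta(b)$. So $\sx$ stays away from $b$ by (a), and $m(b-)=\beta$ by (b). Since $f_\beta''+\beta(f_\beta')^2=\beta$, part (c) follows.

For (d), suppose that $n=m(s)>0$. Let $r$ be the largest point of $\sx\cap[0,s]$, so that $m(r)=n$. On $[r,b)$, Lemma \ref{lem:profile} gives $C\ge n(1-u^2)$, and hence $\Gamma'\ge n^2(1-\Gamma)^2$. Integrating, we get $1-\Gamma(v)\le(1+n^2(v-r))^{-1}$. By (a), $\gx(r)\le\gx(b-)=0$. Therefore
\[
\int_s^b(1-\theta)\le\int_r^b(1-\theta)\le\int_r^b(1-\Gamma)\le\frac{\log(1+n^2b)}{n^2}\le\frac{\sqrt b}n .\qedhere
\]
\end{proof}

Call a time $s\in[0,b)$ \emph{late} if
\[
\ell(s)=\sqrt{b-s}+\frac1\beta\le\frac{\epsilon_0}{1+|h|}.
\]
Every time after a late time is late. At a late time, $b-s\le\epsilon_0^2$ and, by Lemma \ref{lem:profile}, $\lambda\ge(1+|h|)/(2\epsilon_0)$. We can therefore fix $\epsilon_0>0$, depending only on $\xi$, so that every late $s$ satisfies $s\ge b/2$, condition \eqref{large}, and
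\begin{equation}\label{late}
|\theta''|\le\delta\lambda^2\theta',\qquad|\theta'''|\le\tfrac12\delta\lambda^4\theta',\qquad\xi''(1)\le\tfrac{10}9\xi''(\theta(s)).
\end{equation}
The next two propositions show that the support has no gaps at late times, and that it does reach such times.

\begin{proposition}\label{prop:gap}
If $r_1<r_2$ belong to $\sx$ and $r_1$ is late, then $[r_1,r_2]\subset\sx$.
\end{proposition}

\begin{proof}
Suppose not. Since $\sx$ is closed in $[0,b)$, we may assume that $\sx\cap(r_1,r_2)=\emptyset$. The function $g=\Gamma'-\theta'$ is continuous on $[r_1,r_2]$ and smooth in the interior. By Lemma \ref{lem:opt}(a), it has integral zero and is nonpositive at both endpoints. So it attains a nonnegative maximum at an interior point $s$. At this point,
\[
\e C^2\ge\theta',\qquad I=\theta'',\qquad J\le\theta'''.
\]
By \eqref{late}, $|I|\le\delta\lambda^2\,\e C^2$. Theorem \ref{th:key} then gives $J\ge\delta\lambda^4\theta'>\theta'''$, a contradiction.
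\end{proof}

\begin{proposition}\label{prop:reach}
For every $s_0\in[b/2,b)$, there exist $s_1\in(s_0,b)$ and $\beta_1<\infty$, depending only on $s_0$, $\xi$ and $h$, such that $\sx\cap[s_0,s_1]\ne\emptyset$ for all $\beta\in[\beta_1,\infty]$.
\end{proposition}

\begin{proof}
Let $n=\sqrt b/\int_{s_0}^b(1-\theta)$ and $\beta\ge1$. Consider any $s\in(s_0,b)$ with $\sx\cap[s_0,s)=\emptyset$. Then $m\le n$ on $[0,s)$ by Lemma \ref{lem:opt}(d). By \eqref{bridge}, the density of $X_s$ is
\[
\frac{e^{-(x-h)^2/2s}}{\sqrt{2\pi s}}\;\e\exp\Bigl(\int_{[0,s)}\bigl(\Phi(s,x)-\Phi(v,Y_v)\bigr)\,dm(v)\Bigr),
\]
since an atom at $s$ contributes nothing. By \eqref{sandwich}, the integrand is at least $-|Y_v|-\sqrt b-1-nb/2$. Jensen's inequality shows that the density is at least $c_1$ on $[0,1]$, where $c_1>0$ depends only on $n$, $b$ and $h$. By \eqref{area}, $u(s,2\ell(s))\ge1/2$. So, if $\ell(s)\le1/2$, the Cauchy--Schwarz inequality gives
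\begin{equation}\label{blow}
\Gamma'(s)\ge c_1\int_0^{2\ell(s)}C^2\,dx\ge\frac{c_1}{8\ell(s)} .
\end{equation}
Choose $s_1\in(s_0,b)$ and $\beta_1>\max(n,1)$ so that, for $s\ge s_1$ and $\beta\ge\beta_1$, we have $\ell(s)\le1/2$ and the right side of \eqref{blow} exceeds $\max_{[b/2,b]}\theta'$.

Suppose that $\beta\ge\beta_1$ and $\sx\cap[s_0,s_1]=\emptyset$. If $\sx$ meets $(s_1,b)$, then \eqref{blow} applies at the first point of $\sx$ in that interval and contradicts Lemma \ref{lem:opt}(a). Otherwise $\Gamma'>\theta'$ on $[s_1,b)$. As $\Gamma(b-)\le1=\theta(b)$, this gives $\Gamma<\theta$ on $[s_1,b)$, and so $\gx(s_1)<0$. But $m(b-)\le n<\beta$, which contradicts Lemma \ref{lem:opt}(b).
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{th:zero} and \ref{th:pos}]
We treat both theorems together and set $s_\infty=b$.

\emph{The interval.} Choose $s_0\in[b/2,b)$ that is late for all large $\beta$. Let $s_*$ be the time $s_1$ given by Proposition \ref{prop:reach}, and put $q_*=\theta(s_*)$. Apply Proposition \ref{prop:reach} a second time, with $(s_*+b)/2$ in place of $s_0$. We obtain $\beta_*<\infty$ such that, for $\beta\in[\beta_*,\infty]$, the time $s_0$ is late and $\sx$ meets both $[s_0,s_*]$ and $(s_*,b)$. For $\beta=\infty$ the same proposition shows that $\sup\sx=b$. By Proposition \ref{prop:gap}, we have $s_\beta>s_*$ and $[s_*,s_\beta)\subset\sx$. This proves the assertions about the support.

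\emph{Smoothness.} On $(s_*,s_\beta)$ we have $\Gamma=\theta$. Hence $\e C^2=\theta'$ and, by \eqref{ito} and the right-continuity of $m$,
\begin{equation}\label{quot}
\e C_x^2-2m\,\e C^3=\theta''
\end{equation}
at every point of this interval. Since $\e C^3>0$, it follows that $m$ is continuous there. If $m$ has $j$ continuous derivatives, then by \eqref{poly} and induction all the moments $\e\Pi$ have $j+1$. By \eqref{quot}, so does $m$. Thus $m$ is smooth.

\emph{A differential inequality.} Differentiating \eqref{quot} and using \eqref{ito} gives
\[
2m'\,\e C^3=J-\theta'''.
\]
By \eqref{late} and \eqref{quot}, both parts of Theorem \ref{th:key} apply. They give $J-\theta'''\asymp\lambda^4\theta'$ and $\e C^3\asymp\lambda\theta'$. Therefore
\begin{equation}\label{ode}
\delta\lambda\le m\le(1-\delta)\lambda\quad\text{and}\quad m'\asymp m^3\qquad\text{on }(s_*,s_\beta).
\end{equation}

\emph{The upper endpoint.} Let $\beta<\infty$. By Lemma \ref{lem:opt}(c), at time $s_\beta$ we have $C=\beta(1-u^2)$ and $\lambda=\beta$. Letting $s\uparrow s_\beta$ in \eqref{ode} gives
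\begin{equation}\label{atom}
\delta\beta\le m(s_\beta-)\le(1-\delta)\beta ,
\end{equation}
which is the bound on the atom in \eqref{edge}. By continuity, at time $s_\beta$ we also have $\e C^2=1/\xi''(q_\beta)$ and $\e C=\beta(1-q_\beta)$. So \eqref{key1} gives
\[
1\le\xi''(q_\beta)\beta^2(1-q_\beta)\le\tfrac94 .
\]
Together with $\xi''(q_\beta)\le\xi''(1)\le\frac{10}9\xi''(q_\beta)$, this proves \eqref{edge}. It also shows that $b-s_\beta\asymp\beta^{-2}\asymp m(s_\beta-)^{-2}$. If instead $\beta=\infty$, then $m(s)\ge\delta/(2\sqrt{b-s})$, so $m(s_\beta-)^{-2}=0=b-s_\beta$.

\emph{The rates.} By \eqref{ode}, $-(m^{-2})'\asymp1$. Integrating from $s$ to $s_\beta$ gives, in both cases,
\[
m(s)^{-2}\asymp b-s,\qquad m'(s)\asymp(b-s)^{-3/2}.
\]
For $s=\xi'(t)$ we have $\gamma(t)=m(s)$ and $\gamma'(t)=\xi''(t)m'(s)$. By \eqref{late}, $\xi''(t)\asymp\xi''(1)$ and $b-s\asymp\xi''(1)(1-t)$. This proves \eqref{rates}.
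\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:entropy}]
Let $\eta(y)=\log(2\cosh y)-y\tanh y$. This function is bounded and continuous, and $\partial_\beta f_\beta(x)=-\beta^{-2}\eta(\beta x)$. For $\beta\in[\beta_*,\infty)$, define
\begin{equation}\label{S}
S_\beta=\e\eta(\beta X_{s_\beta})-\frac{\beta^2}2\int_{s_\beta}^b(1-\theta).
\end{equation}
We first identify $S_\beta$ as the entropy. For $\tilde\beta$ near $\beta$, let $\tilde m$ equal $m$ on $[0,s_\beta)$ and $\tilde\beta$ on $[s_\beta,b)$. By \eqref{atom}, $\tilde m$ is admissible at $\tilde\beta$, and
\[
\Delta(s_\beta,\cdot)=f_{\tilde\beta}-f_\beta+\tfrac12(\tilde\beta-\beta)(b-s_\beta).
\]
By \eqref{parisi} and \eqref{compare} with $s=s_\beta$,
\[
F_{\tilde\beta}-F_\beta\le\e(f_{\tilde\beta}-f_\beta)(\tilde X_{s_\beta})+\frac{\tilde\beta-\beta}2\int_{s_\beta}^b(1-\theta)=-(\tilde\beta-\beta)\frac{S_\beta}{\beta^2}+o(|\tilde\beta-\beta|).
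\]
This holds for both signs of $\tilde\beta-\beta$. Since $\beta\mapsto\beta F_\beta$ is convex, $F$ is differentiable at $\beta$ and $F_\beta'=-S_\beta/\beta^2$. Now let $\phi_N(\beta)=N^{-1}\log\sum_\sigma e^{\beta H_N(\sigma)}$. The entropy per spin equals $\phi_N-\beta\phi_N'$. The functions $\phi_N$ are convex and converge almost surely to $\beta F_\beta$, so their derivatives converge at $\beta$. Hence the entropy per spin tends to $-\beta^2F'_\beta=S_\beta$.

To estimate \eqref{S}, we use
\[
(\log2)(1-\tanh^2y)\le\eta(y)\le(1+|y|)(1-\tanh^2y).
\]
The lower bound is a classical inequality for the binary entropy. It follows from the expansion $\eta(y)=\log2-\sum_{j\ge1}\frac{\tanh^{2j}y}{2j(2j-1)}$, whose coefficients add up to $\log2$. The upper bound follows from $\eta(y)=\log(1+e^{-2|y|})+|y|(1-\tanh|y|)$. By \eqref{key1} at time $s_\beta$,
\[
S_\beta\le\frac1\beta\,\e\bigl[(1+\beta|X_{s_\beta}|)C\bigr]\le\frac1{\delta\beta^2\xi''(q_\beta)} .
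\]
In the other direction, $\int_{s_\beta}^b(1-\theta)=\int_{q_\beta}^1(1-t)\xi''(t)\,dt\le\frac12\xi''(1)(1-q_\beta)^2$. So \eqref{edge} gives
\[
S_\beta\ge(1-q_\beta)\Bigl(\log2-\frac{\xi''(1)\beta^2(1-q_\beta)}4\Bigr)\ge\frac{\log2-5/8}{\xi''(1)\beta^2}.
\]
Since $\log2>5/8$, this proves the estimate for $S_\beta$. The estimate for the free energy follows from $F_\beta-F_\infty=\int_\beta^\infty v^{-2}S_v\,dv$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th:field}]
If $\Gamma'<1/\xi''(1)$ everywhere, then $\Gamma-\theta$ is strictly decreasing, and $\sx$ is a single point by Lemma \ref{lem:opt}(a). For finite $\beta$, Lemmas \ref{lem:back} and \ref{lem:opt}(c) give $C\le\lambda\le\beta$. This settles the case $\beta^2\xi''(1)<1$.

Assume now that $\beta^2\xi''(1)\ge1$, and put $L=\sqrt b+\sqrt{\xi''(1)}\ge\ell(0)$. By Lemma \ref{lem:profile}, $u(0,|h|)\ge\tanh(|h|/2L)$. Since $\Gamma$ is nondecreasing,
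\[
1-\Gamma(s)\le1-\Gamma(0)\le4e^{-|h|/L}\qquad\text{for all }s<b .
\]
By Lemma \ref{lem:opt}(a), every $s\in\sx$ then satisfies $b-s\le4\xi''(1)e^{-|h|/L}$. Let $|h|$ be large, depending only on $\xi$. If $\beta\ge2(1+|h|)/\epsilon_0$, all points of $\sx$ are late, and $\sx$ is connected by Proposition \ref{prop:gap}. If $\beta<2(1+|h|)/\epsilon_0$, Lemma \ref{lem:profile} gives
\[
\Gamma'\le5\beta^2(1-\Gamma)\le80\,\epsilon_0^{-2}(1+|h|)^2e^{-|h|/L}<\frac1{\xi''(1)},
\]
and $\sx$ is a single point.
\end{proof}

\appendix
\section{Appendix}

The following tail estimate justifies the use of the maximum principle in Lemma \ref{lem:back}. Here the constants may depend on $\beta$, $m$, $b$ and the order of the derivative.

\begin{lemma}\label{lem:tail}
If $\beta<\infty$ and $m\le\beta$ is a step function, then $\partial_x^jC/C$ is bounded on $[0,b]\times\rz$ for every $j\ge1$.
\end{lemma}

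\begin{proof}
By symmetry, it suffices to show that for $x\ge0$, uniformly in $s$,
\begin{equation}\label{tails}
1-u\le Ke^{-2\beta x},\qquad|\partial_x^j\Phi|\le Ke^{-2\beta x}\quad(j\ge2),\qquad C\ge K^{-1}e^{-2\beta x}.
\end{equation}
These bounds hold for $f_\beta$. Suppose that they hold for $\varphi=\Phi(r,\cdot)$ and that $m$ is constant on $[s,r)$. Put $Z=W_{r-s}$. By the Cole--Hopf formula, $\Phi(s,x)=m^{-1}\log\e e^{m\varphi(x+Z)}$, to be read as $\e\varphi(x+Z)$ when $m=0$. Let $\e'$ be the expectation with density proportional to $e^{m\varphi(x+Z)}$. As $\varphi$ is $1$-Lipschitz, this density lies between $K^{-1}e^{-m|Z|}$ and $Ke^{m|Z|}$.

Evaluating derivatives of $\varphi$ at $x+Z$, we have $u=\e'\varphi'$ and $C=\e'\varphi''+m\,\e'(\varphi'-u)^2$. More generally, $\partial_x^j\Phi-\e'\varphi^{(j)}$ is a linear combination of joint cumulants, of order at least two, of $\varphi',\dots,\varphi^{(j-1)}$. These cumulants do not change when $\varphi'$ is replaced by $\varphi'-1$. For $x\ge0$, the variables $|\varphi'-1|$ and $|\varphi^{(i)}|$ with $i\ge2$ are at most $Ke^{-2\beta x+2\beta|Z|}$, and $\varphi''\ge K^{-1}e^{-2\beta x-2\beta|Z|}$. Integrating gives \eqref{tails} at time $s$. Induction over the finitely many steps of $m$ completes the proof.
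\end{proof}

\begin{thebibliography}{99}

\bibitem{ACprop} A.~Auffinger and W.-K.~Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161 (2015).

\bibitem{ACuniq} A.~Auffinger and W.-K.~Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{AC17} A.~Auffinger and W.-K.~Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45 (2017).

\bibitem{ACZ} A.~Auffinger, W.-K.~Chen and Q.~Zeng. The SK model is infinite step replica symmetry breaking at zero temperature. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{HBC} H.-B.~Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032 (2026).

\bibitem{WKC} W.-K.~Chen. Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound. \emph{Ann. Probab.} 45 (2017).

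\bibitem{CGPR} W.-K.~Chen, D.~Gamarnik, D.~Panchenko and M.~Rahman. Suboptimality of local algorithms for a class of max-cut problems. \emph{Ann. Probab.} 47 (2019).

\bibitem{CHL} W.-K.~Chen, M.~Handschy and G.~Lerman. On the energy landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related Fields} 171 (2018).

\bibitem{Guerra} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{JT16} A.~Jagannath and I.~Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.} 144 (2016).

\bibitem{JT17} A.~Jagannath and I.~Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. \emph{Probab. Theory Related Fields} 167 (2017).

\bibitem{L1} P.~Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756 (2026).

\bibitem{L2} P.~Lopatto. Parisi measure of the Sherrington--Kirkpatrick model with external field. arXiv:2610.00127 (2026).

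\bibitem{OAI} OpenAI. Full support of the zero-temperature Sherrington--Kirkpatrick order parameter. Preprint, github.com/openai/math (2026).

\bibitem{Pan} D.~Panchenko. The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} 42 (2014).

\bibitem{Pankov} S.~Pankov. Low temperature solution of the Sherrington--Kirkpatrick model. \emph{Phys. Rev. Lett.} 96 (2006).

\bibitem{Parisi} G.~Parisi. Infinite number of order parameters for spin-glasses. \emph{Phys. Rev. Lett.} 43 (1979).

\bibitem{Tal} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006).

\bibitem{TAP} D.~J.~Thouless, P.~W.~Anderson and R.~G.~Palmer. Solution of `Solvable model of a spin glass'. \emph{Philos. Mag.} 35 (1977).

\bibitem{Zhou1} Y.~Zhou. Existence of full replica symmetry breaking for the Sherrington--Kirkpatrick model at low temperature. Preprint (2025).

\bibitem{Zhou2} Y.~Zhou. On the Gardner transition in the Ising pure $p$-spin glass II. arXiv:2608.06523 (2026).

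\end{thebibliography}

\end{document}
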